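\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Si}{\Sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\vph}{\varphi}
\newcommand{\na}{\nabla}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\Ub}{\overline U}
\newcommand{\hS}{\widehat\Sigma}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Real}{Re}

\title{\sc Large surfaces of constant mean curvature spanning knots and links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the solution of Rellich's conjecture from discs to surfaces of higher topological type. A tame rectifiable knot of genus $g$ in a ball of radius $R$ is shown to bound both a small and a large (possibly branched) surface of constant mean curvature $H$, for every $0<|H|<1/R$ and in every genus $\gamma\le g$. In the same range of $H$, two curves with non-zero linking number bound both a small and a large annulus. No Douglas condition is assumed. The large surfaces are found by minimising a mountain pass level over all boundary parametrisations and all conformal structures.
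\end{abstract}

\section{Introduction}

Rellich's conjecture asserts that a Jordan curve in $\R^3$ bounds two discs of any small constant mean curvature $H\neq0$, just as a circle bounds two spherical caps. The \emph{small} disc was found by Heinz \cite{He}, and by Hildebrandt \cite{Hi} for all $|H|R\le1$, where $R$ is the radius of a ball containing the curve. The \emph{large} disc is a saddle point of the energy. Its existence was established by Brezis and Coron \cite{BC} for $0<|H|R<1$, and independently through the work of Struwe \cite{St1,St2} and Steffen \cite{Sf}.

Here we consider the same question for the Douglas problem, in which there may be several boundary curves and the surface has a prescribed genus. As in the classical theory, we regard
$$E(u)=\frac12\int_\Si|\na u|^2+\frac{2H}3\int_\Si u\cdot u_x\wedge u_y$$
as a function of both the map $u:\Si\to\R^3$ and the conformal structure of $\Si$.

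For minimisers of the energy this problem is well studied. Minimal surfaces of a given type exist under the condition of Douglas, which asks that surfaces of this type achieve strictly less area than all simpler ones \cite{D2,Co,Jo,TT}, and small $H$-surfaces of higher connectivity go back to Werner \cite{We}. Douglas \cite{D1} observed that his condition is automatically satisfied by two interlocked curves. For large solutions much less is known. The Dirichlet problem has been studied on multiply connected domains, see e.g.\ \cite{Ta}, but its solutions need not be conformal. Gluing methods give surfaces of higher genus that span a circle \cite{Ka}, and Gaia and Li \cite{GL} recently obtained closed surfaces in $3$-manifolds, for almost every $H$ and with an upper bound on the genus. To our knowledge it has remained open whether large surfaces of a prescribed higher type exist for general contours, even for annuli spanning two linked curves.

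We prove that they do, in the full range $0<|H|R<1$ and for every genus up to the Seifert genus of the boundary.

As in \cite{BC}, we attach to each Dirichlet problem a mountain pass level $M$ and then minimise $M$. In the present setting the domain varies as well, and two new points have to be understood. First, minimising sequences of domains can degenerate, and since $E$ is not bounded below we cannot simply discard the parts of the surface that are lost. We show that $M$ is nonetheless lower semicontinuous. Secondly, the limit could have the wrong topological type. We show that $M$ can be lowered by inserting a neck wherever the surface crosses itself, as Douglas and Courant did for the area. A theorem of Gabai \cite{Ga} then implies that a surface whose genus is too small must cross itself.

In section~\ref{s:def} we set up the variational problem and state the results. Section~\ref{s:ex} establishes the existence of minimisers, section~\ref{s:neck} treats the insertion of necks, and section~\ref{s:top} determines the topological type of the minimisers. Some standard facts about the volume functional are collected in the appendix.

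\section{Definition of the variational problem}\label{s:def}

\subsection{Admissible surfaces}

Let $\Gamma=\Gamma_1\cup\dots\cup\Gamma_k$ be a union of disjoint, oriented, rectifiable Jordan curves in the closed ball $\overline B_R$ about the origin, and let $0<|H|<1/R$. Replacing $u$ by $-u$ and $\Gamma$ by $-\Gamma$ changes the sign of $H$, so we assume throughout that $H>0$.

By a \emph{surface} $\Si$ we mean a compact Riemann surface with smooth boundary and without closed components. It may be disconnected, and its genus is the sum of the genera of its components. In local coordinates $z=x+iy$ we consider the system
\begin{equation}\label{eq:H}
\Delta u=2H\,u_x\wedge u_y .
\end{equation}

\begin{defn}
An \emph{$H$-surface spanning $\Gamma$} is a map $u\in H^1\cap C^0(\Si,\R^3)$ which is a smooth and weakly conformal solution of \eqref{eq:H} in the interior, and which restricts to an orientation preserving homeomorphism $\partial\Si\to\Gamma$. It is \emph{small} if $\max|u|\le R$ and \emph{large} if $\max|u|>1/H$.
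\end{defn}

We recall from \cite{HW} that a non-constant conformal solution of \eqref{eq:H} satisfies
\begin{equation}\label{eq:HW}
u_z=a z^{n-1}+o(|z|^{n-1}),\qquad a\in\C^3\setminus\{0\},\quad a\cdot a=0,\quad n\ge1,
\end{equation}
in a coordinate centred at any interior point. Thus branch points ($n\ge2$) are isolated, preimages of points are discrete in the interior, and the unit normal $N$ extends continuously across branch points.

A \emph{datum} is a pair $(\Si,\vph)$ where $\vph:\partial\Si\to\overline B_R$ is continuous, has finite length, is not locally constant and is the trace of an $H^1$ map. It is \emph{admissible} if $\Si$ has $k$ boundary circles and $\vph$ maps these weakly monotonically and with degree one onto $\Gamma_1,\dots,\Gamma_k$. For integers $\gamma\ge0$ and $\kappa\le k$ we set
$$\cS_\gamma:=\{(\Si,\vph)\text{ admissible}:\ \mathrm{genus}(\Si)\le\gamma\},\qquad
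\cS^\kappa:=\{(\Si,\vph)\text{ admissible}:\ \chi(\Si)\ge\kappa\}.$$
Both classes contain the union of $k$ discs and consist of surfaces of bounded genus.

\subsection{The small and the large level}

We write $\{f,g\}:=\frac12(f_x\wedge g_y+g_x\wedge f_y)$ and
$$D(f):=\int|\na f|^2,\qquad T(f,g,h):=\int f\cdot\{g,h\},\qquad Q(f):=T(f,f,f),$$
so that $E=\frac12D+\frac{2H}3Q$. We also set
$$S:=(32\pi)^{1/3},\qquad \delta:=\tfrac14(1-H^2R^2),\qquad R_1:=\tfrac12(R+1/H).$$
If $U$ is a bounded weak solution of \eqref{eq:H} and $w\in H^1_0(\Si,\R^3)$ then, compare the appendix,
\begin{equation}\label{eq:exp}
E(U+w)=E(U)+\tfrac12L_U(w)+\tfrac{2H}3Q(w),\qquad L_U(w):=D(w)+4H\,T(U,w,w).
\end{equation}

For the disc the following two lemmas are due to Hildebrandt \cite{Hi} and to Brezis and Coron \cite{BC}. We prove them in section~\ref{s:dir}, since we need constants that are independent of the datum.

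\begin{lemma}\label{l:small}
For every datum there is a unique weak solution $U$ of \eqref{eq:H} with trace $\vph$ and $|U|\le 1/H$. It satisfies $|U|\le R$, it minimises $E$ among all maps with trace $\vph$ that are bounded by $R_1$, and
\begin{equation}\label{eq:coerc}
L_U(w)\ge\delta D(w)\quad\text{for all }w\in H^1_0 .
\end{equation}
\end{lemma}

We call $U$ the \emph{small solution} of the datum and define
$$m(\Si,\vph):=E(U),\qquad J:=\inf_{w\in H^1_0,\ Q(w)\ne0}\frac{L_U(w)}{|Q(w)|^{2/3}},\qquad M(\Si,\vph):=m(\Si,\vph)+\frac{J^3}{24H^2}.$$

\begin{lemma}\label{l:large}
For every datum we have $\delta S\le J<S$, and there is $w\in H^1_0$ such that $\Ub:=U+w$ solves \eqref{eq:H}, $L_U(w)=6(M-m)$ and
\begin{equation}\label{eq:ray}
E(U+tw)=m+(M-m)(3t^2-2t^3).
\end{equation}
\end{lemma}

We call any such $\Ub$ a \emph{large solution} of the datum. It has energy $M$, and $\max|\Ub|>1/H$ by the uniqueness in Lemma~\ref{l:small}. We note that
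\begin{equation}\label{eq:gap}
\frac{(\delta S)^3}{24H^2}\le M-m<\frac{4\pi}{3H^2}.
\end{equation}

\subsection{Main results}

Our first result holds for all systems of curves.

\begin{thm}[Existence of minimisers]\label{t:1}
Let $\cS$ be one of the classes $\cS_\gamma$ or $\cS^\kappa$. Then $m$ and $M$ both attain their infimum over $\cS$. The small solution of a minimiser of $m$ is a small $H$-surface spanning $\Gamma$, and any large solution of a minimiser of $M$ is a large $H$-surface spanning $\Gamma$.
\end{thm}

In particular, a connected large $H$-surface of genus $\gamma$ exists whenever $M$ satisfies the analogue of the Douglas condition. The next two theorems need no such assumption.

A Seifert surface of a tame link $\Gamma$ is a compact, oriented, embedded surface with boundary $\Gamma$ and no closed components. We write $\chi(\Gamma)$ for the largest Euler characteristic and $g(\Gamma)$ for the least genus of a Seifert surface. We say that $\Gamma$ is \emph{interlocked} if, whenever it is divided into two non-empty sublinks, some component of one sublink has non-zero linking number with the other sublink. This holds for every knot and for any two curves with non-zero linking number. The Seifert surfaces of an interlocked link are connected, so that $\chi(\Gamma)=2-2g(\Gamma)-k$.

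\begin{thm}[Prescribed genus]\label{t:2}
Let $\Gamma\subset\overline B_R$ be tame and interlocked and let $0<|H|R<1$. Then for every $\gamma\in\{0,\dots,g(\Gamma)\}$ there are both a small and a large connected $H$-surface of genus $\gamma$ spanning $\Gamma$. For $\gamma=0$ tameness is not needed.
\end{thm}

\begin{thm}[Prescribed Euler characteristic]\label{t:3}
Let $\Gamma\subset\overline B_R$ be any tame link and let $0<|H|R<1$. Then for every $\kappa\equiv k \pmod 2$ with $\chi(\Gamma)\le\kappa\le k$ there are both a small and a large $H$-surface of Euler characteristic $\kappa$ spanning $\Gamma$.
\end{thm}

The case $k=1$, $\gamma=0$ of Theorem~\ref{t:2} is the theorem of Brezis and Coron, while $k=2$, $\gamma=0$ gives a large annulus spanning any two linked curves. The energies of the small surfaces, and likewise of the large ones, decrease strictly with $\gamma$. A knot of genus $g$ thus bounds at least $2g+2$ distinct $H$-surfaces. We do not claim that these surfaces are free of branch points, and we make no claim for $\gamma>g(\Gamma)$.

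\section{Existence of minimisers}\label{s:ex}

Given finitely many points of a surface, we denote by $\lambda_r$ the logarithmic cut-off function that vanishes on the coordinate (half-)discs of radius $r$ about these points and equals $1$ outside those of radius $\sqrt r$. As $D(\lambda_r)\to0$, we have $\lambda_rf\to f$ in $H^1$ for every bounded $f\in H^1$. We also use that $E$ is continuous along uniformly bounded sequences that converge in $H^1$.

\subsection{A priori estimates for the Dirichlet problem}\label{s:dir}

\begin{proof}[Proof of Lemma~\ref{l:small}]
For $|v|\le R_1$ the integrand of $E(v)$ is a quadratic form in $\na v$ which is at least $\frac16|\na v|^2$. Hence $E$ is coercive and weakly lower semicontinuous on the set of such maps with trace $\vph$. This set contains the harmonic extension of $\vph$, so there is a minimiser $U$. Comparing $U$ with $(1-s\xi)U$, for $0\le\xi\in C_c^\infty$ and $s\downarrow0$, gives
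$$\Delta|U|^2\ge2(1-H|U|)|\na U|^2\ge0$$
in the weak sense. Thus $|U|\le R<R_1$, and so $U$ solves \eqref{eq:H}. The same inequality shows that every solution with trace $\vph$ that is bounded by $1/H$ is bounded by $R$.

We prove \eqref{eq:coerc} for any solution with $|U|\le R$, using a positive supersolution in the spirit of \cite{JK}. We may assume that $w\in C^\infty_c$. Setting
$$\na^Uw:=(w_x+H\,U_y\wedge w,\ w_y-H\,U_x\wedge w)$$
and using $T(U,w,w)=T(w,U,w)$, we complete the square to get
\begin{equation}\label{eq:square}
L_U(w)\ge\int|\na^Uw|^2-H^2\int|\na U|^2|w|^2 .
\end{equation}
Let $H<K<1/R$, $\rho:=|U|$ and $\psi:=(1-K\rho)e^{K\rho}$, which is a positive $C^2$ function. Where $\rho>0$ we write $U=\rho n$ and find
$$\Delta\rho=\rho|\na n|^2+2H\rho^2\,n\cdot n_x\wedge n_y\ge\rho(1-H\rho)|\na n|^2.$$
Consequently
$$-\Delta\psi\ge K^2e^{K\rho}\big[(1+K\rho)|\na\rho|^2+(1-H\rho)\rho^2|\na n|^2\big]\ge K^2|\na U|^2\psi ,$$
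and the resulting inequality also holds where $\rho=0$. Testing it with $|w|^2/\psi$, and using $w\cdot\na^Uw=w\cdot\na w$, yields
$$K^2\int|\na U|^2|w|^2\le\int\big|\na|w|\big|^2\le\int|\na^Uw|^2 .$$
So $D(w)\le4\int|\na^Uw|^2$, while \eqref{eq:square} gives $L_U(w)\ge(1-H^2/K^2)\int|\na^Uw|^2$. Letting $K\uparrow1/R$ proves \eqref{eq:coerc}.

Finally, suppose that $U\neq U'$ are two such solutions with the same trace. Then $t\mapsto E(U+t(U'-U))$ is a polynomial of degree at most three with strict local minima at both $0$ and $1$, which is impossible.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:large}]
We follow \cite{BC}. The bound $J\ge\delta S$ is a consequence of \eqref{eq:coerc} and the isoperimetric inequality \eqref{eq:iso}.

Next take a coordinate centred at an interior point where $\na U\ne0$, and a positive orthonormal basis of $\R^3$ with $\beta:=U_x(0)\cdot e_1+U_y(0)\cdot e_2<0$. Let $\omega(z):=2(xe_1+ye_2+e_3)/(1+|z|^2)$, for which $\omega_x\wedge\omega_y=4(\omega-e_3)/(1+|z|^2)^2$. For a fixed cut-off function $\xi$, the maps $w_\eps:=\xi\,\omega(\cdot/\eps)$ satisfy
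$$D(w_\eps)=8\pi+O(\eps^2),\quad Q(w_\eps)=4\pi+O(\eps^3),\quad T(U,w_\eps,w_\eps)=2\pi\beta\eps+O(\eps^2|\log\eps|).$$
Hence $J<8\pi/(4\pi)^{2/3}=S$.

Let now $Q(w_n)=-1$ and $L_U(w_n)\to J$. By \eqref{eq:coerc} we may assume that $w_n=w+r_n$ with $r_n\rightharpoonup0$ in $H^1_0$. Then \eqref{eq:weak} gives $J=L_U(w)+D(r_n)+o(1)$ and $Q(w)+Q(r_n)\to-1$. Therefore
$$J\le J|Q(w)|^{2/3}+J|Q(r_n)|^{2/3}+o(1)\le L_U(w)+\tfrac JS D(r_n)+o(1).$$
As $J<S$ we get $r_n\to0$, so $J$ is attained. We rescale $w$ so that $L_U(w)=-2HQ(w)$, which means that $L_U(w)=J^3/(4H^2)$. The Euler--Lagrange equation of the quotient then says that $w$ is a critical point of \eqref{eq:exp}, and \eqref{eq:ray} follows from \eqref{eq:exp}.
\end{proof}

From \eqref{eq:exp} and the definition of $J$ we obtain, with $\ell^2:=J^3/(4H^2)$, that
\begin{equation}\label{eq:well}
E(U+w)\ge m\ \text{ if }L_U(w)\le\ell^2,\qquad E(U+w)\ge M\ \text{ if }L_U(w)=\ell^2 .
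\end{equation}
This allows us to estimate $M$ from above using paths that need not start exactly at $U$.

\begin{lemma}\label{l:path}
There are constants $\eta,C>0$, depending only on $H$ and $R$, such that the following holds for every datum.
\begin{itemize}
\item[(i)] If $v$ has trace $\vph$ and $|v|\le R$ then $D(v-U)\le C(E(v)-m)$.
\item[(ii)] If $(v_t)_{t\ge0}$ is a continuous path in $U+H^1_0$ with $D(v_0-U)\le\eta$ and $E(v_t)\to-\infty$ as $t\to\infty$, then $\sup_tE(v_t)\ge M$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $w=v-U$ and $\theta=(R_1-R)/(2R)$. Since $|U+(1+\theta)w|\le R_1$, this map has energy at least $m$, that is $\frac12L_U(w)+\frac{2H}3(1+\theta)Q(w)\ge0$. Thus $E(v)-m\ge\frac{\theta}{2(1+\theta)}L_U(w)$, and we apply \eqref{eq:coerc}.

(ii) We have $L_U\le3D$, so $\eta=(\delta S)^3/(24H^2)$ ensures that $L_U(v_0-U)<\ell^2$. By \eqref{eq:well} the path has to leave the set $\{L_U(\cdot-U)\le\ell^2\}$, and it has energy at least $M$ when it does so.
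\end{proof}

Degenerating domains will produce additional boundary circles on which the boundary values are constant. These can be removed.

\begin{lemma}\label{l:fill}
Let $(\Si,\vph)$ be a datum, and let $\Si^c$ be obtained by gluing discs conformally onto some boundary circles on which $\vph$ is constant. If $\Si^c$ has no closed component, then $m(\Si^c,\vph)\le m(\Si,\vph)$ and $M(\Si^c,\vph)\le M(\Si,\vph)$.
\end{lemma}

\begin{proof}
Identify the added discs with $\{|z|\le1\}$. For $\rho\in(0,1]$ remove the discs $\{|z|<\rho\}$ from $\Si^c$, and prescribe the original constants on the new circles. Let $m(\rho)$ and $M(\rho)$ be the levels of this datum, and let $m(0)$ and $M(0)$ be those of $(\Si^c,\vph)$. Extending maps by constants shows that $m(\rho)$ is non-decreasing.

The function $m(\rho)$ is also continuous on $[0,1]$. At $\rho>0$ this follows by pulling back with radial diffeomorphisms whose dilatation tends to $1$. At $\rho=0$ it follows by replacing the small solution $U$ on $\Si^c$ by $p+\lambda_\rho(U-p)$ in each added disc, where $p\in\overline B_R$ is the relevant constant.

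Now let $0\le\rho'<\rho$ and extend the ray \eqref{eq:ray} for $\rho$ by constants. It starts at a map that is bounded by $R$ and has energy $m(\rho)$. By uniform continuity of $m(\cdot)$, Lemma~\ref{l:path} gives $M(\rho')\le M(\rho)$ whenever $\rho-\rho'$ is less than a fixed positive number. Hence $M(0)\le M(1)$.
\end{proof}

\subsection{No loss of boundary curves}\label{s:bdry}

Let $(\Si_n,\vph_n)$ be admissible data of a fixed topological type for which $m(\Si_n,\vph_n)$ is bounded. Their small solutions $U_n$ then have bounded Dirichlet integral. We fix three distinct points on each $\Gamma_j$ and mark one preimage of each of them on $\partial\Si_n$. This imposes a three-point-condition on every boundary curve at the price of additional parameters for the domain, as is done for cylinders in \cite{Ru}.

We use the Deligne--Mumford compactness theorem for bordered surfaces with marked boundary points, see \cite[Section 4]{Liu}. Since every boundary circle carries three marked points, all components are stable and no boundary circle can shrink to a point. The theorem then takes the following form.

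After passing to a subsequence, there is a compact Riemann surface $\hS$, possibly with closed components, and a finite set $\cN\subset\hS$ that is divided into pairs of interior points and pairs of boundary points. Let $\hS_\rho$ be the complement of the coordinate (half-)discs of radius $\rho$ about $\cN$. There are orientation preserving embeddings $\iota_n$ into $\Si_n$, defined on $\hS_\rho$ for every small $\rho>0$ once $n$ is large, such that
\begin{itemize}
\item $\iota_n$ maps $\partial\hS\cap\hS_\rho$ into $\partial\Si_n$, and the marked points are the images of fixed distinct points of $\partial\hS\setminus\cN$;
\item the pulled-back conformal structures converge smoothly on $\hS_\rho$ to that of $\hS$;
\item $\Si_n\setminus\iota_n(\hS_\rho)$ consists of one annulus for each interior pair and of one strip, with two sides on $\partial\Si_n$, for each boundary pair.
\end{itemize}

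\begin{lemma}\label{l:bdry}
A subsequence of $\vph_n\circ\iota_n$ converges locally uniformly on $\partial\hS\setminus\cN$ to a continuous map $\vph:\partial\hS\to\Gamma$ with the following properties.
\begin{itemize}
\item[(i)] $\vph$ takes the same value $p$ at both points of a boundary pair. For each $\eps>0$, if $\rho$ is small and then $n$ is large, $|\vph_n-p|\le\eps$ on both sides of the corresponding strip.
\item[(ii)] Each $\Gamma_j$ is parametrised weakly monotonically and with degree one by exactly one circle of $\partial\hS$, and $\vph$ is constant on all other circles.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a small $\eps>0$ and call an arc of $\partial\Si_n$ \emph{short} if its image has length at most $\eps$. A short arc contains at most one marked point. There is $\eps'>0$ such that any two points of $\partial\Si_n$ whose images are $\eps'$-close lie on the same circle and bound a short arc.

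Let $x\in\partial\hS$. By the Courant--Lebesgue Lemma \cite{Co}, if $\rho$ is small and $n$ is large, there is a half-circle about $x$, of radius between $\rho$ and $\sqrt\rho$, whose image under $U_n\circ\iota_n$ has length less than $\eps'$. If $x\notin\cN$, then the boundary arc enclosed by this half-circle is short, because the complementary arc contains at least two marked points. This gives equicontinuity away from $\cN$.

For a boundary pair we choose such half-circles about both points. They bound a strip in $\Si_n$ without marked points, whose two sides lie on the same boundary circle $C$. The rest of $C$ consists of two arcs $X$ and $Y$, each joining the end points of one half-circle. Now $X$ or $C\setminus X$ is short, and so is $Y$ or $C\setminus Y$. The arcs $X$ and $Y$ cannot both be short, as together they contain three marked points. Hence both sides of the strip lie in a single short arc. This proves (i) and the continuity of $\vph$.

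It follows that $\vph$ maps each circle of $\partial\hS$ into some $\Gamma_j$, with a non-decreasing lift and thus with non-negative degree. As the sides of the strips carry arbitrarily little length, the degrees over $\Gamma_j$ add up to one. This proves (ii).
\end{proof}

\subsection{Convergence of minimising sequences}

\begin{prop}\label{p:lsc}
Let $\Lambda$ be one of the levels $m$ or $M$, and let $(\Si_n,\vph_n)$ be admissible data of a fixed topological type with $\Lambda(\Si_n,\vph_n)\to c<\infty$. Then there is an admissible datum $(\Si,\vph)$ with $\Lambda(\Si,\vph)\le c$ such that $\Si$ has at most the genus and at least as many components as $\Si_n$.
\end{prop}

\begin{proof}
We use the notation of section~\ref{s:bdry}. Let $\Si'$ be the union of the components of $\hS$ that have boundary, and let $\Si''\subset\Si'$ be the union of those on which $\vph$ is not locally constant. Let $\Si$ be obtained from $\Si''$ by filling in the circles on which $\vph$ is constant.

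The embeddings $\iota_n$ show that the genus of $\Si$ is at most that of $\Si_n$. Every component of $\Si_n$ has a boundary circle, and so gives rise to at least one component of $\Si$. By Lemmas~\ref{l:fill} and \ref{l:bdry} it is therefore enough to prove that $(\Si'',\vph)$ is a datum with $\Lambda(\Si'',\vph)\le c$.

Choose large solutions $\Ub_n=U_n+w_n$. By \eqref{eq:coerc} and \eqref{eq:gap} the integrals $D(w_n)$ are bounded, so by \eqref{eq:sup} the maps $U_n$ and $\Ub_n$ are uniformly bounded. After passing to a subsequence, their pull-backs converge to maps $U$ and $\Ub=U+w$, weakly in $H^1$ and almost everywhere on each $\Si'\cap\hS_\rho$. These limits are bounded, lie in $H^1(\Si')$ and have trace $\vph$. They solve \eqref{eq:H} away from $\cN$ by the weak continuity of Jacobians, and across $\cN$ by a cut-off argument with $\lambda_r$. So they are continuous on $\Si'$ by Lemma~\ref{l:wente}, and $U|_{\Si''}$ is the small solution of the datum $(\Si'',\vph)$ by Lemma~\ref{l:small}.

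If $\Lambda=m$, the claim now follows from the lower semicontinuity of the non-negative integrand of $E$. So let $\Lambda=M$. Along a further subsequence we can define polynomials
\begin{align*}
d(t)&:=\lim D(U_n+tw_n)-D\big((U+tw)|_{\Si''}\big),\\
q(t)&:=\lim Q(U_n+tw_n)-Q\big((U+tw)|_{\Si''}\big).
\end{align*}

\emph{Claim:} For every $t$ we have $d(t)\ge S|q(t)|^{2/3}$.

We use a splitting in the manner of \cite{BL}. Fix $t$ and write $v_n=U_n+tw_n$ and $v=U+tw$. On $\Si'\setminus\Si''$ the boundary values of $v$ are locally constant, so \eqref{eq:iso} applies there. As $|\cdot|^{2/3}$ is subadditive, it suffices to prove the claim with $\Si'$ in place of $\Si''$.

Let $\eps>0$. Define a map $a$ on $\Si'$ by $a=\lambda_rv$ near the interior points of $\cN$, by $a=p+\lambda_r(v-p)$ near the boundary points of $\cN$, with $p$ as in Lemma~\ref{l:bdry}, and by $a=v$ elsewhere. For small $r$, both $a$ and $v$ have Dirichlet integral at most $\eps^2$ on $\{a\ne v\}$. Moreover $|a-\vph|\le\eps/2$ on $\partial\Si'$, and the length of $a|_{\partial\Si'}$ is bounded independently of $\eps$.

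We transplant $a$ to a map $a_n$ on $\Si_n$ by means of $\iota_n$, extending it by $p$ over each strip and by zero over the annuli and the closed components. Let $r_n:=v_n-a_n$. These maps are uniformly bounded, their boundary values have bounded length, and by Lemma~\ref{l:bdry} we have $|r_n|\le\eps$ on $\partial\Si_n$ for large $n$. Expanding, and using Stokes' formula \eqref{eq:stokes} in the second line, we get
\begin{align*}
D(v_n)&=D(r_n)+D(a_n)+2\int\na a_n\cdot\na r_n,\\
Q(v_n)&=Q(r_n)+Q(a_n)+3T(r_n,a_n,v_n)+O(\eps).
\end{align*}
The gradient of $a_n$ is supported in the image of a fixed set $\Si'\cap\hS_\rho$. On this set $r_n\to v-a$ boundedly almost everywhere, and the gradients of $r_n$ and $v_n$ converge weakly. So the mixed terms converge to $2\int\na a\cdot\na(v-a)$ and $3T(v-a,a,v)$, which are both $O(\eps)$. Thus for large $n$
$$D(v_n)-D(v)=D(r_n)+O(\eps),\qquad Q(v_n)-Q(v)=Q(r_n)+O(\eps).$$
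Applying \eqref{eq:isoeps} to $r_n$, and letting first $n\to\infty$ and then $\eps\to0$, proves the claim.

From now on $m$, $M$, $L_U$ and $\ell$ refer to $(\Si'',\vph)$. Set $e:=\frac12d+\frac{2H}3q$ and $q_*:=4\pi/H^3$. The claim implies that
\begin{equation}\label{eq:e}
e(t)\ge0\ \text{ if }|q(t)|\le q_*,\qquad e(t)\ge\frac{4\pi}{3H^2}\ \text{ if }|q(t)|=q_* .
\end{equation}
The integrands $\frac R2|\na U_n|^2\pm U_n\cdot\{U_n,U_n\}$ are non-negative, so lower semicontinuity gives $|q(0)|\le\frac R2d(0)$. Hence $e(0)\ge\frac H3|q(0)|$, and at $t=0$ the second bound of \eqref{eq:e} holds whenever $|q(0)|\ge q_*$.

By \eqref{eq:ray} and \eqref{eq:gap}, the polynomial
$$P(t):=\lim E(U_n+tw_n)=E\big((U+tw)|_{\Si''}\big)+e(t)$$
satisfies $P\le c$ on $[0,\infty)$ and tends to $-\infty$. By \eqref{eq:well} and \eqref{eq:e}, it is non-negative as long as $L_U(tw)\le\ell^2$ and $|q(t)|\le q_*$. So there is a first time $t_0\ge0$ at which $L_U(t_0w)\geq\ell^2$ or $|q(t_0)|\ge q_*$. At this time
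$$c\ge P(t_0)\ge\min\Big(M,\ m+\frac{4\pi}{3H^2}\Big)=M.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:1}]
The classes $\cS$ contain finitely many topological types. They are preserved by lowering the genus and by increasing the number of components. So Proposition~\ref{p:lsc} shows that $\Lambda=m$ and $\Lambda=M$ attain their infima. Let $(\Si,\vph)$ be a minimiser, and let $u=U$ or $u=\Ub$ accordingly.

Let $\Si_\sigma$ be obtained by adding $\sigma h$ to a conformal metric, where $h$ is a smooth symmetric tensor supported in the interior. Then $(\Si_\sigma,\vph)\in\cS$. As $Q$ does not depend on the metric,
$$E_\sigma(v)=E(v)+\sigma B_h(v)+O(\sigma^2)D(v)$$
for a quadratic form $B_h$, and $B_h(v)=0$ for all $h$ precisely if $v$ is weakly conformal.

If $\Lambda=m$, then $m\le E_\sigma(U)$ for both signs of $\sigma$, so $B_h(U)=0$. If $\Lambda=M$, we use that $E_\sigma(U)=m(\Si_\sigma,\vph)+O(\sigma)$. Lemma~\ref{l:path} thus applies on $\Si_\sigma$ to the ray $U+tw$. As \eqref{eq:ray} has its only maximum on $[0,\infty)$ at $t=1$, we obtain
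$$M\le M(\Si_\sigma,\vph)\le\max_{t\ge0}E_\sigma(U+tw)=M+\sigma B_h(\Ub)+o(\sigma),$$
so $B_h(\Ub)=0$. In both cases $u$ is weakly conformal.

It remains to show that $\vph$ is injective. Otherwise it is equal to a constant $p$ on an arc $\{y=0\}$. The extension $u(x,-y):=2p-u(x,y)$ is then a weak, hence smooth, conformal solution of \eqref{eq:H} whose gradient vanishes along this arc. By \eqref{eq:HW}, $u$ is constant on a component of $\Si$. This is impossible, since each boundary circle is mapped onto a curve $\Gamma_j$.
\end{proof}

\section{Opening of crossings}\label{s:neck}

A \emph{crossing} of an $H$-surface $u$ is a pair of interior points $z_1,z_2$, neither of them a branch point, with $u(z_1)=u(z_2)$ and $N(z_1)\ne N(z_2)$. This includes two sheets that touch with opposite orientations.

\begin{prop}\label{p:neck}
Let $(\Si,\vph)$ be admissible and let $(\Lambda,u)$ be either $(m,U)$ or $(M,\Ub)$. Suppose that $u$ is conformal and has a crossing $z_1,z_2$. Then there is a surface $\Si_\eps$, obtained from $\Si$ by joining $z_1$ to $z_2$ with a neck, such that $\Lambda(\Si_\eps,\vph)<\Lambda(\Si,\vph)$.
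\end{prop}

\begin{proof}
We first lower the energy of the single map $u$ by a classical construction, compare \cite{D1,Co}. Let $p=u(z_1)$. In coordinates $z$ and $\zeta$ centred at $z_1$ and $z_2$, the map $u-p$ is given by
$$u_1(z)=\Real(az)+O(|z|^2),\qquad u_2(\zeta)=\Real(b\zeta)+O(|\zeta|^2),$$
where $a,b\in\C^3$ are non-zero and $a\cdot a=b\cdot b=0$. As the normals differ, $a$ and $b$ are not proportional. Since $\C^3$ contains no isotropic plane, it follows that $a\cdot b\neq0$.

Choose $\tau\in\C$ with $|\tau|=\eps^2$ and $\tau\,a\cdot b=\eps^2|a\cdot b|$. We obtain $\Si_\eps$ by removing $\{|z|<\eps\}$ and $\{|\zeta|<\eps\}$ and gluing the two circles by $z\zeta=\tau$. Let $r:=\eps^{3/4}$, and let $\xi$ be a radial cut-off function with $\xi=1$ on $\{|z|\le r/2\}$, $\xi=0$ on $\{|z|\ge r\}$ and $|\na\xi|\le C/r$. We set
$$h_1(z):=\xi(z)u_2(\tau/z),\qquad h_2(\zeta):=\xi(\zeta)u_1(\tau/\zeta),\qquad u^\eps:=u+h_1+h_2 ,$$
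where $h_1$ and $h_2$ are understood to vanish outside their own side of the neck. On the gluing circle both sides give the value $p+u_1(z)+u_2(\zeta)$, so $u^\eps\in H^1(\Si_\eps)$.

We have $|h_1|\le C\eps^2/|z|$ and $|\na h_1|\le C\eps^2/|z|^2$. By conformal invariance,
$$\int_{|z|>\eps}|\na h_1|^2\le\int_{|\zeta|<\eps}|\na u|^2+O(\eps^4/r^2).$$
Furthermore
\begin{align*}
\int_{|z|>\eps}\na u\cdot\na h_1&=-\int_{|z|>\eps}\Delta u\cdot h_1-\int_0^{2\pi}\Real(ae^{i\theta})\cdot\Real(b\tau e^{-i\theta})\,d\theta+O(\eps^3)\\
&=-\pi\eps^2|a\cdot b|+O(\eps^2r).
\end{align*}
The same estimates hold for $h_2$.

On the modified regions, the integrals of $\{u^\eps,u^\eps\}$ and $\{u,u\}$ agree by Stokes' theorem. Both maps are within $O(r)$ of $p$ there and have Dirichlet integral $O(r^2)$. Hence $Q(u^\eps)-Q(u)=O(r^3)$, and altogether
\begin{equation}\label{eq:gain}
E(u^\eps)\le E(u)-2\pi|a\cdot b|\,\eps^2+o(\eps^2).
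\end{equation}
If $\Lambda=m$, then $|u^\eps|\le R_1$ for small $\eps$, and we conclude by Lemma~\ref{l:small}.

Let now $\Lambda=M$ and $u=U+w$. With $\lambda=\lambda_r$ the logarithmic cut-off at $z_1$ and $z_2$, we consider the path
$$v_t:=u^\eps+(t-1)\lambda w,\qquad t\ge0,$$
on $\Si_\eps$. Since $u^\eps=u$ wherever $\lambda\ne0$, and since $u$ solves \eqref{eq:H}, we have for $s=t-1$
$$E(v_t)-E(u^\eps)=E(u+s\lambda w)-E(u)=s^2(A_\eps+sB_\eps).$$
As $\lambda w\to w$ in $H^1_0(\Si)$, comparison with \eqref{eq:ray} shows that $A_\eps\to-3(M-m)$ and $B_\eps\to-2(M-m)$. So for small $\eps$ we have $E(v_t)\le E(u^\eps)$ for all $t\ge0$, and $E(v_t)\to-\infty$.

It remains to check that $v_0$ is close to the small solution $U_\eps$ of $(\Si_\eps,\vph)$. The map $\lambda U$ is defined on $\Si_\eps$, is bounded by $R$ and satisfies $E(\lambda U)\to m$. On the other hand, any weak limit of the $U_\eps$ away from $z_1,z_2$ is an $H^1$ map on $\Si$ with trace $\vph$ that is bounded by $R$. Thus $\liminf E(U_\eps)\ge m$, and Lemma~\ref{l:path}(i) gives $D(\lambda U-U_\eps)\to0$. We also have $D(v_0-\lambda U)=D(u^\eps-\lambda u)\to0$. Lemma~\ref{l:path}(ii) and \eqref{eq:gain} now yield $M(\Si_\eps,\vph)\le E(u^\eps)<M$.
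\end{proof}

\section{Topology of minimisers}\label{s:top}

We finally show that the topology of $\Gamma$ forces crossings. Throughout this section $u:\Si\to\R^3$ is an $H$-surface spanning $\Gamma$.

\begin{lemma}\label{l:sheets}
Let $z_1\ne z_2$ be interior points with $u(z_1)=u(z_2)$ which are not branch points. If there is no crossing near the pair $(z_1,z_2)$, then $u$ maps suitable neighbourhoods of $z_1$ and $z_2$ onto the same embedded disc.
\end{lemma}

\begin{proof}
The two sheets are graphs over their common oriented tangent plane, and they satisfy the same mean curvature equation. Their difference $f$ solves a linear elliptic equation without zero order term. As there are no crossings, $\na f=0$ on $\{f=0\}$. If $f$ did not vanish identically near the origin, some disc in $\{f\ne0\}$ would touch $\{f=0\}$, contradicting Hopf's boundary point lemma.
\end{proof}

\begin{lemma}\label{l:link}
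Suppose that $\Si=\Si_A\sqcup\Si_B$, where the two parts span sublinks $A$ and $B$, and that there is no crossing in $\Si_A\times\Si_B$. Then $\lk(\Gamma_j,A)=0$ for every $\Gamma_j\subset B$, and likewise with $A$ and $B$ interchanged.
\end{lemma}

\begin{proof}
Let $c$ be a circle in the interior of $\Si_B$ that is parallel and close to the boundary circle over $\Gamma_j$. Then $u\circ c$ is homotopic to $\Gamma_j$ in $\R^3\setminus A$. We can choose $c$ so that $u\circ c$ avoids the images of all branch points, as this excludes only countably many points of $\Si_B$.

We claim that $c_\tau:=(u+\tau N)\circ c$ is disjoint from $u(\Si_A)$ for small $\tau>0$. Otherwise $u(z_i)=c_{\tau_i}(\theta_i)$ for some $\tau_i\downarrow0$, $\theta_i\to\theta$ and $z_i\to z\in\Si_A$. Then $u(z)=u(c(\theta))$, so $z$ is an interior point and not a branch point. By Lemma~\ref{l:sheets}, $u(z_i)$ and $u(c(\theta_i))$ lie on one fixed embedded disc. But they differ by a small non-zero normal vector, which is impossible. Hence $\lk(\Gamma_j,A)=\lk(c_\tau,A)=0$.
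\end{proof}

For a compact oriented surface $F$, let $\chi_-(F)$ be the sum of $\max(0,-\chi)$ over its components. We use the following theorem of Gabai \cite[Corollary 6.18]{Ga}: if $X$ is a compact oriented $3$-manifold and $\alpha\in H_2(X,\partial X)$ is represented by a continuous map $(F,\partial F)\to(X,\partial X)$, then $\alpha$ is also represented by a properly embedded surface $F'$ with $\chi_-(F')\le\chi_-(F)$.

\begin{prop}\label{p:gabai}
If $\Gamma$ is tame and $u$ has no crossings, then $\chi(\Si)\le\chi(\Gamma)$.
\end{prop}

\begin{proof}
\emph{Step 1: every interior point $z$ has a neighbourhood $W$ such that $u(W)$ is a $C^1$ graph over a disc in $N(z)^\perp$.}

We only need to consider branch points. By \eqref{eq:HW}, for a suitable $W$ the projection of $u|_{W\setminus\{z\}}$ to $N(z)^\perp$ is a finite connected covering of a punctured disc. Let $\vartheta$ generate its group of deck transformations and let $f=u\cdot N(z)$. The function $f-f\circ\vartheta$ sums to zero over each orbit, so it vanishes somewhere. Its zero set is closed, and it is open by Lemma~\ref{l:sheets}. Thus $f=f\circ\vartheta$ and $u(W)$ is a graph, which is $C^1$ since $N$ is continuous.

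\emph{Step 2: there is a continuous map $\tilde u:\Si\to\R^3$, equal to $u$ on $\partial\Si$, that maps the interior into $\R^3\setminus\Gamma$.}

Let $Z$ be the set of interior points that $u$ maps to $\Gamma$, and let $z\in Z$. For points of $\R^3$ near $u(z)$, let $h$ be the height above the graph $u(W)$ in the direction $N(z)$. Let $V$ be a small half-disc, disjoint from $W$, about the unique boundary point with image $u(z)$. Removing the branch points and the preimages of $u(z)$ from the interior of $V$ leaves a connected set $V'$ that is dense in $V$. By Lemma~\ref{l:sheets} the zero set of $h\circ u$ in $V'$ is open. So $h\circ u$ is either positive, negative or identically zero on $V'$.

We set $s(z)=-1$ in the first case and $s(z)=1$ in the other two. Then $s(z)h\le0$ on $\Gamma$ near $u(z)$. Hence $u+\tau s(z)N$ avoids $\Gamma$ on a neighbourhood of $z$, for all sufficiently small $\tau>0$.

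The same graph and the same set $V'$ determine $s$ at all points of $Z$ near $z$, so $s$ is locally constant on $Z$. As $Z$ is closed in the interior of $\Si$, we can extend $s$ to a continuous function from the interior to $[-1,1]$ that is locally constant near $Z$. Then $\tilde u:=u+\tau sN$ has the required properties, provided the positive continuous function $\tau$ is small enough and tends to zero at $\partial\Si$.

\emph{Step 3: conclusion.}

Let $X\subset S^3$ be the complement of an open tubular neighbourhood of $\Gamma$. Remove a thin collar from $\Si$ and retract $S^3\setminus\Gamma$ onto $X$. This turns $\tilde u$ into a map $(\Si,\partial\Si)\to(X,\partial X)$ that represents the class of the Seifert surfaces.

If a component of $\Si$ is a disc then, by the loop theorem, the corresponding $\Gamma_j$ bounds an embedded disc that is disjoint from the rest of $\Gamma$. Deleting this component and $\Gamma_j$ lowers $\chi(\Si)$ by one and $\chi(\Gamma)$ by at least one. So we may assume that there are no discs, and thus that $\chi_-(\Si)=-\chi(\Si)$.

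Gabai's theorem gives an embedded surface $F'$ in the same class with $\chi_-(F')\le-\chi(\Si)$. We cap off its inessential boundary curves, join adjacent oppositely oriented boundary curves by annuli, and discard closed components. These operations do not increase $\chi_-$, and they leave a Seifert surface $F''$ of $\Gamma$. Hence $\chi(\Gamma)\ge\chi(F'')\ge-\chi_-(F'')\ge\chi(\Si)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:2}]
Let $(\Si,\vph)$ minimise $m$ or $M$ over $\cS_\gamma$, and let $u$ be the corresponding $H$-surface of Theorem~\ref{t:1}. A neck between two different components does not change the genus. So by Proposition~\ref{p:neck} there are no crossings between different components. As $\Gamma$ is interlocked, Lemma~\ref{l:link} shows that $\Si$ is connected. This settles the case $\gamma=0$.

Suppose that the genus of $\Si$ is less than $\gamma$. Then adding any neck gives another element of $\cS_\gamma$, so $u$ has no crossings at all. Proposition~\ref{p:gabai} yields $\mathrm{genus}(\Si)\ge g(\Gamma)\ge\gamma$, a contradiction. Thus every minimiser has genus exactly $\gamma$. In particular, for $1\le\gamma\le g(\Gamma)$ the infimum over $\cS_\gamma$ is strictly less than the infimum over $\cS_{\gamma-1}$.
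\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:3}]
Let $(\Si,\vph)$ minimise $m$ or $M$ over $\cS^\kappa$. If $\chi(\Si)>\kappa$, then $\chi(\Si)\ge\kappa+2$ by parity, so adding any neck gives another element of $\cS^\kappa$. Propositions~\ref{p:neck} and \ref{p:gabai} then imply that $\chi(\Si)\le\chi(\Gamma)\le\kappa$, a contradiction.
\end{proof}

\appendix
\section{Appendix}

\subsection{Wente's inequality}

We need Wente's inequality \cite{Wen} with a constant that does not depend on the surface, and recall the proof from \cite{To}.

\begin{lemma}\label{l:wente}
For $f,g\in H^1(\Si,\R^3)$ there is $\psi\in H^1_0\cap C^0(\Si,\R^3)$ with $\Delta\psi=\{f,g\}$ and
$$\|\psi\|_{L^\infty}+\|\na\psi\|_{L^2}\le C\|\na f\|_{L^2}\|\na g\|_{L^2},$$
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
It is enough to consider smooth scalar functions and the right-hand side $df\wedge dg$. Let $G$ be the Green function with pole $x$. Its regular level sets $C_s=\{G=s\}$, $s>0$, are unions of closed curves with $\int_{C_s}|\na G|=1$. So
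$$\Big|\int_{G>s}df\wedge dg\Big|\le\int_{C_s}|\na f|\int_{C_s}|\na g|\le\Big(\int_{C_s}\frac{|\na f|^2}{|\na G|}\Big)^{1/2}\Big(\int_{C_s}\frac{|\na g|^2}{|\na G|}\Big)^{1/2}.$$
Integrating in $s$ and using the coarea formula gives $|\psi(x)|\le\|\na f\|_{L^2}\|\na g\|_{L^2}$. Testing the equation with $\psi$ then bounds $\na\psi$.
\end{proof}

In particular, a weak solution $u$ of \eqref{eq:H} whose trace is continuous and bounded by $R$ is continuous on $\Si$, with
\begin{equation}\label{eq:sup}
|u|\le R+CH\,D(u).
\end{equation}
It is also smooth in the interior \cite{Wen}.

\subsection{Properties of the volume functional}

For $f,g,h\in H^1\cap C^0$, where $h|_{\partial\Si}$ has finite length, Stokes' theorem gives
\begin{equation}\label{eq:stokes}
T(f,g,h)-T(g,f,h)=\frac12\int_{\partial\Si}\det(f,g,dh).
\end{equation}
To see this, smooth $f$ and $g$ first and then pass to the limit uniformly and in $H^1$.

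By Lemma~\ref{l:wente}, $T$ extends from $C_c^\infty\times H^1\times H^1$ to a bounded trilinear form on $H^1_0\times H^1\times H^1$. By density, $T(w,f,g)=T(f,w,g)$ for $w\in H^1_0$ and bounded $f$. This yields \eqref{eq:exp}, which also defines $E(U+w)$ for unbounded $w$. If $r_n\rightharpoonup0$ in $H^1_0$ and $f,g\in H^1$ are fixed, then
\begin{equation}\label{eq:weak}
T(r_n,f,g)\to0\quad\text{and}\quad T(r_n,f,r_n)\to0 .
\end{equation}
The second statement follows from Rellich's compactness theorem if $f$ is smooth, and by density in general.

For a smooth map $v$ from a closed oriented surface, $|Q(v)|/3$ is the modulus of the integral of the winding number of $v$, and the area of $v$ is at most $\frac12D(v)$. The isoperimetric inequality \cite[4.5.9]{Fe} thus gives
\begin{equation}\label{eq:iso}
S|Q(v)|^{2/3}\le D(v).
\end{equation}
By capping off and approximating, this also holds for $v\in H^1_0(\Si)$ and for bounded $v\in H^1(\Si)$ with locally constant trace.

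Finally, let $v\in H^1$ be bounded with $|v|\le\eps$ on $\partial\Si$, and set $v':=(|v|-\eps)_+\,v/|v|\in H^1_0$. Then $D(v')\le D(v)$ and $v'\cdot\{v',v'\}=(|v'|/|v|)^3\,v\cdot\{v,v\}$. Hence $|Q(v)-Q(v')|\le\frac32\eps D(v)$, and so
\begin{equation}\label{eq:isoeps}
|Q(v)|\le\big(D(v)/S\big)^{3/2}+\tfrac32\,\eps\, D(v).
\end{equation}

\end{document}
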